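\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dimH}{\dim_{\mathrm{H}}}
\newcommand{\dimAs}[1]{\dim_{\mathrm{A}}^{#1}}
\DeclareMathOperator{\load}{load}

\title{Attainable Assouad spectra of self-similar sets}
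\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which shapes the Assouad spectrum of a self-similar set can have when no separation condition is assumed.
The difference between the spectrum and the Hausdorff dimension always satisfies two differential inequalities.
Conversely, every $C^1$ function satisfying these inequalities strictly on a compact subinterval of $(0,1)$ is attained exactly on that interval, and so is every small Lipschitz perturbation of it.

Already in the plane, the spectrum can encode an arbitrary increasing Lipschitz function.
The proofs rest on an exact formula for the two-scale branching function of a family of planar self-similar sets, in terms of the positions of the non-zero digits of the translation parameters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A non-empty compact set $K\subset\R^d$ is \emph{self-similar} if $K=\bigcup_i f_i(K)$ for a finite family of contracting similarities $f_i$.
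However the pieces $f_i(K)$ overlap, the Hausdorff and box dimensions of $K$ are equal \cite{Falconer}.
The effect of overlaps on \emph{local} covering numbers is much less well understood.

These numbers are recorded by the \emph{two-scale branching function} of Orgov\'anyi and Rutar \cite{OR}.
Given a base $b>1$, it is defined for $0\leq v\leq u$ by
\begin{equation*}
    \beta_K(u,v)=\log\sup_{z\in K}N_{b^{-u}}\bigl(K\cap B(z,b^{-v})\bigr).
\end{equation*}
Here $N_r$ is the covering number by balls of radius $r$, and all logarithms are taken in base $b$.
The \emph{Assouad spectrum} of Fraser and Yu \cite{FY1} is
\begin{equation*}
    \dimAs\theta K=\limsup_{u\to\infty}\frac{\beta_K(u,\theta u)}{(1-\theta)u},\qquad 0<\theta<1,
\end{equation*}
and does not depend on $b$.
We call $\psi_K(\theta)\coloneqq\dimAs\theta K-\dimH K$ the \emph{excess} of $K$.

The excess of a self-similar set vanishes under the weak separation property \cite{FHOR}.
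It also vanishes for systems on the line with algebraic parameters and no exact overlaps \cite[Theorem~7.3.1]{FraserBook}, by the estimates of \cite{FY2} and a theorem of Shmerkin \cite{Shmerkin}.
The general case is the subject of \cite[Question~17.5.3]{FraserBook}, and the prevailing expectation has been that the excess always vanishes; see \cite[Section~7.3]{FraserBook} and \cite{FFK,FraserFlat}.

For arbitrary subsets of $\R^d$, the possible Assouad spectra were classified by Rutar \cite{Rutar}.
For inhomogeneous attractors whose cylinders are not too concentrated, they were classified in \cite{OR}, and there all non-constant behaviour is inherited from the condensation set.
We take up the classification problem for self-similar sets themselves.
There are two main contributions.
\begin{itemize}
    \item We find two inequalities satisfied by the excess of every self-similar set, and show that they are essentially the only restrictions.
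        Thus overlaps alone produce an infinite-dimensional cone of spectra.
    \item We compute $\beta_K$, up to an error $o(u)$, for a family of planar self-similar sets.
        The formula allows $\beta_K$ to be prescribed independently at infinitely many scales, although the family has only finitely many real parameters.
\end{itemize}
We now state these results in detail.

\subsection{Classification of the excess}
Our main result is the following.
\begin{itheorem}\label{it:class}
    The excess $\psi=\psi_K$ of any self-similar set $K\subset\R^d$ is locally Lipschitz on $(0,1)$, and for almost every $\theta$,
    \begin{equation}\label{e:cone}
        0\leq\theta(1-\theta)\psi'(\theta)\leq\psi(\theta).
    \end{equation}
    Conversely, let $I\subset(0,1)$ be a compact interval, and suppose $\psi\in C^1(I)$ satisfies both inequalities in \eqref{e:cone} strictly at every point of $I$.
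    Then there are $d\in\N$ and a self-similar set $K\subset\R^d$ such that
    \begin{equation*}
        \dimAs\theta K=\dimH K+\psi(\theta)\qquad\text{for all }\theta\in I.
    \end{equation*}
    The same conclusion holds for every function sufficiently close to $\psi$ in the Lipschitz norm.
\end{itheorem}
In particular, the locally Lipschitz solutions of \eqref{e:cone} are precisely the locally uniform limits of excesses of self-similar sets (Remark~\ref{r:closure}).
The interval $I$ cannot be replaced by $(0,1)$.
Indeed, $\sqrt\theta$ satisfies \eqref{e:cone} strictly, whereas $\psi_K(\theta)\leq\frac{\theta}{1-\theta}\dimH K$ by \cite[Proposition~3.1]{FY1}.

All of the sets that we construct are generated by homotheties with a common ratio $1/b$, where $b$ is an integer.
Their Hausdorff dimension equals their similarity dimension, so there are no exact overlaps.

\subsection{Spectra of planar self-similar sets}
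The ambient dimension in Theorem~\ref{it:class} depends on $\psi$, but much of the flexibility is already present in the plane.
\begin{itheorem}\label{it:plane}
    For every compact interval $I\subset(0,1)$ there are constants $c_1,c_2,c_3>0$ with the following property.
    For every increasing $1$-Lipschitz function $\chi\colon I\to[0,1]$, there is a self-similar set $K\subset\R^2$ such that
    \begin{equation*}
        \dimAs\theta K=c_1+\frac{c_2}{1-\theta}+c_3\chi(\theta)\qquad\text{for all }\theta\in I.
    \end{equation*}
\end{itheorem}
Throughout, monotonicity is meant in the weak sense.
As an illustration, we characterize the possible sets of phase transitions.
\begin{icorollary}\label{ic:phase}
    Let $0<\theta_1<\theta_2<1$.
    A set $D$ is the set of points of $(\theta_1,\theta_2)$ at which the Assouad spectrum of some planar self-similar set is not differentiable if and only if $D$ is a $G_{\delta\sigma}$ subset of $(\theta_1,\theta_2)$ of Lebesgue measure zero.
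\end{icorollary}
\begin{proof}
    By Zahorski's theorem \cite{Zahorski,FP}, the non-differentiability sets of Lipschitz functions on $\R$ are exactly the null $G_{\delta\sigma}$ sets.
    This gives necessity, since the spectrum is locally Lipschitz.
    Conversely, after adding an affine function and rescaling, any Lipschitz function can serve as $\chi$ in Theorem~\ref{it:plane}.
\end{proof}

\subsection{A formula for the two-scale branching function}\label{ss:formula}
Both theorems are proved using the following sets.
\begin{definition}\label{d:datum}
    A \emph{datum} is a tuple of integers $(b,c,p,m)$ with $2\leq p\leq b$ and $1\leq c,m\leq b$.
    For $t\in[0,1/b]^m$, let $K_t\subset\R^2$ be the attractor of the maps $z\mapsto(z+\mathbf d)/b$, where $\mathbf d$ ranges over
    \begin{itemize}
        \item the \emph{ordinary digits} $(j,k)$, for integers $0\leq j<c$ and $1\leq k<b$, and
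        \item the \emph{special digits} $(j+a\cdot t,0)$, for integers $0\leq j<b$ and $a\in\{0,\ldots,p-1\}^m$.
    \end{itemize}
    There are $N=(b-1)c+bp^m$ digits, of which a proportion $\rho=bp^m/N$ are special.
    We write
    \begin{equation*}
        h=\log N,\qquad\varepsilon=\log p,\qquad W=m\varepsilon,\qquad\sigma=(1-\rho)\log c+\rho(1+W),
    \end{equation*}
    and call the datum \emph{regular} if $\sigma+\log 2<1$.
\end{definition}
Here $h$ is the similarity dimension, and $\sigma$ is the expected dimension of a typical horizontal slice.

We choose $t$ by prescribing where its non-zero digits may occur.
Given infinite sets $S_1,\ldots,S_m\subset\{2,3,\ldots\}$, the \emph{random parameter with support $(S_i)$} is
\begin{equation*}
    t_i=\sum_{k\in S_i}\tau_{i,k}b^{-k},\qquad 1\leq i\leq m,
\end{equation*}
where the $\tau_{i,k}$ are independent and uniform on $\{0,\ldots,b-1\}$.
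A \emph{schedule} is a tuple $\cQ=(\cQ_1,\ldots,\cQ_m)$ of infinite sets of positive integers, and its \emph{load} is
\begin{equation*}
    \load\cQ=\sup_{\eta>0}\ \limsup_{u\to\infty}\ \varepsilon\sum_{i=1}^m\#\bigl(\cQ_i\cap[\eta u,u]\bigr).
\end{equation*}
\begin{itheorem}\label{it:formula}
    Fix a regular datum and a schedule $\cQ$ with $\load\cQ<1-\sigma$.
    Let $t$ be the random parameter with support $S_i=\N\cap\bigcup_{Q\in\cQ_i}(Q,Q+Q^{2/3}]$.
    Then almost surely $\dimH K_t=h$ and, uniformly in $0\leq v\leq u$,
    \begin{equation*}
        \beta_{K_t}(u,v)=h(u-v)+\varepsilon\sum_{i=1}^m\bigl|[0,v]\cap(\cQ_i-[0,u-v])\bigr|+o(u),
    \end{equation*}
    where $|\cdot|$ denotes Lebesgue measure.
\end{itheorem}
The mechanism is as follows.
The special digits carry more entropy than a line can hold, so exponentially many copies of $K_t$ of size $b^{-v}$ lie within distance $O(b^{-v})$ of each other.
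The positions of these copies can only be told apart at finer scales, and the digits of $t$ decide at which scales this happens.

The idea of trapping surplus entropy in a line is due to Baker, Fraser and M\'ath\'e \cite{BFM}, who used it to increase the box dimension of inhomogeneous self-similar sets.
Theirs is the closest earlier construction that we know.
Very well approximable translations were used to produce super-exponentially close cylinders in \cite{Baker,BK}.
For self-affine sets, it was recently shown that even the box dimension can oscillate with the scale \cite{SelfAffine}.
Our lower bounds use the energy method from Kaufman's proof of the projection theorem \cite{Kaufman}, together with approximation by separated subsystems as in \cite{PS}.
Realizing a spectrum as a supremum of simple pieces follows \cite{Rutar,OR}.
The main new difficulty there is that self-similarity repeats whatever is built at one scale at many other scales, and the repetitions must all stay below the target.

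\subsection{Further thoughts: the line and the boundary cases}
All of our sets contain a line segment.
We therefore obtain no information on whether the excess vanishes for every self-similar subset of $\R$.

We also do not decide which functions on the boundary of the cone \eqref{e:cone} are attained, or whether $C^1$ can be replaced by Lipschitz in Theorem~\ref{it:class}.
For instance, can the spectrum of a self-similar set be constant on infinitely many intervals, with different values?
Finally, we make no attempt to minimize $d$ or $\dimH K$.

\section{Branching functions of self-similar sets}
\subsection{A change of variables}
Let $K\subset\R^d$ be self-similar with $h=\dimH K$.
For a \emph{level} $n\geq0$ and a \emph{depth} $s\geq0$, write
\begin{equation*}
    e_K(n,s)=\beta_K(n+s,n)-hs,\qquad\text{and}\qquad E_K(x)=\limsup_{n\to\infty}\frac{e_K(n,xn)}{n}\quad\text{for }x>0.
\end{equation*}
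Since $\R^d$ is doubling, changing $n$ and $s$ by $O(1)$ changes $e_K(n,s)$ by $O(1)$.
We may therefore round $n$ and $s$ to integers, and use the maximum norm on $\R^d$.
By definition,
\begin{equation}\label{e:change}
    E_K(x)=x\,\psi_K(\theta)\qquad\text{where}\qquad\theta=\frac1{1+x}.
\end{equation}
If $E$ and $\psi$ are related in this way, then $E'(x)=\psi(\theta)-\theta(1-\theta)\psi'(\theta)$.
Hence \eqref{e:cone} is equivalent to
\begin{equation}\label{e:cone-E}
    0\leq xE'(x)\leq E(x),
\end{equation}
and likewise for the strict inequalities.

If $K$ and $K'$ are generated by homotheties of ratio $1/b$, then so is $K\times K'$.
Counting grid cubes shows that the dimensions add, and that
\begin{equation}\label{e:product}
    e_{K\times K'}(n,s)=e_K(n,s)+e_{K'}(n,s)+O(1).
\end{equation}

\subsection{The necessary conditions}
The next lemma proves the first half of Theorem~\ref{it:class}.
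\begin{lemma}\label{l:necessary}
    The function $E_K$ is increasing and $E_K(x)/x$ is decreasing.
    Consequently $E_K$ is locally Lipschitz and satisfies \eqref{e:cone-E} almost everywhere.
\end{lemma}
\begin{proof}
    For every $w\geq0$, every point of $K$ lies in a similar copy $f(K)\subset K$ whose ratio is comparable to $b^{-w}$.
    Applying one such map $f$ to a ball gives
    \begin{equation*}
        e_K(n+w,s)\geq e_K(n,s)-O(1).
    \end{equation*}
    Since $E_K(x)/x=\limsup_{s\to\infty}e_K(s/x,s)/s$, this quotient is decreasing.

    Next, take a maximal $b^{-(n+s)}$-separated subset of $K\cap B(z,b^{-n})$, and through each of its points take a copy of $K$ with ratio comparable to $b^{-(n+s)}$.
    These copies lie in a ball of radius $O(b^{-n})$.
    A ball of radius $b^{-(n+s+w)}$ meets $O(1)$ of them.
    Since $K$ has box dimension $h$, it follows that
    \begin{equation*}
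        e_K(n,s+w)\geq e_K(n,s)-o(w)-O(1).
    \end{equation*}
    Hence $E_K$ is non-negative and increasing.
    It is finite since $e_K(n,s)\leq ds+O(1)$, and the last claim follows.
\end{proof}
\begin{remark}\label{r:closure}
    The two monotonicity properties are preserved by pointwise limits and by mollification on the multiplicative group $(0,\infty)$.
    Adding a small multiple of $\sqrt x$ to a smooth solution of \eqref{e:cone-E} makes both inequalities strict.
    This gives the description of the closure stated after Theorem~\ref{it:class}.
\end{remark}

\section{A family of planar self-similar sets}
In this section and the next, we fix a regular datum and a random parameter $t$ with support $(S_i)$, and write $K=K_t$.
Note that $0\in K\subset[0,2]\times[0,1]$.

Let $\cI$ be the set of $N$ labels of the digits in Definition~\ref{d:datum}.
For a word $w\in\cI^n$ put
\begin{equation*}
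    z(w)=\sum_{k=1}^nb^{-k}\mathbf d_{w_k}\in K.
\end{equation*}
The \emph{row} of $w$ is the sequence of second coordinates of its digits.
The second coordinate of $z(w)$ lies in $b^{-n}\Z$ and determines the row.

\subsection{Reduction to a sumset}
Writing $\{\cdot\}$ for the fractional part, let
\begin{equation*}
    \cD_n=\Bigl\{\sum_{y=0}^{n-1}a_yb^y:a_y\in\{0,\ldots,p-1\}\Bigr\}\qquad\text{and}\qquad T_n=\bigl\{(\{t\cdot A\},0):A\in\cD_n^m\bigr\}.
\end{equation*}
For $A\in\cD_n^m$, we denote by $a_{i,y}$ the coefficient of $b^y$ in $A_i$.
\begin{lemma}\label{l:sumset}
    For integers $n,s\geq0$, we have $\beta_K(n+s,n)=\log N_{b^{-s}}(K+T_n)+O(1)$.
\end{lemma}
\begin{proof}
    We have $b^nK=\bigcup_{w\in\cI^n}(K+b^nz(w))$ and $b^nz(w)\in T_n+\Z^2$.
    So the part of $b^nK$ in any unit ball is covered by $O(1)$ translates of $K+T_n$.

    Conversely, words of special digits give $b^nz(w)=(C+t\cdot A,0)$ for every integer $0\leq C<b^n$ and every $A\in\cD_n^m$.
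    Since $\sum_it_i\leq1$, we may take $C=b^n-1-\lfloor t\cdot A\rfloor$.
    Thus $b^nK$ contains a translate of $K+T_n$, which has bounded diameter.
\end{proof}

\subsection{Hausdorff dimension and separated subsystems}
We use the following theorem of Rapaport \cite{Rapaport}.
If a finite system of similarities of $\R$ has algebraic contraction ratios and no exact overlaps, then the dimension of each of its self-similar measures is the minimum of $1$ and the ratio of entropy to Lyapunov exponent.
These measures are exact dimensional \cite{FH}, so this is also their entropy dimension.
\begin{definition}
    For $\eta>0$, an \emph{$\eta$-block} is a set $Z_0\subset\cI^{L_0}$, for some $L_0\in\N$, with at least $b^{(h-\eta)L_0}$ elements, of which at most $b^{(\sigma+\eta)L_0}$ have any given row.
    It is \emph{separated} if $|z(w)-z(w')|\geq10b^{-L_0}$ for all distinct $w,w'\in Z_0$.
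\end{definition}
There are countably many blocks, and only the property of being separated depends on $t$.
\begin{lemma}\label{l:blocks}
    Almost surely, there is a separated $\eta$-block for every $\eta>0$, and $\dimH K=h$.
\end{lemma}
\begin{proof}
    The $t_i$ are independent and non-atomic, so almost surely $1,t_1,\ldots,t_m$ are rationally independent.
    Fix such a $t$, and choose $t_0\in\R$ rationally independent of these numbers.

    Let $w$ be uniform in $\cI^n$, and write $z_1(w)$ for the first coordinate of $z(w)$.
    Let $\pi_k=1$ if $w_k$ is ordinary and $\pi_k=0$ otherwise, and put
    \begin{equation*}
        X=z_1(w)+t_0\sum_{k=1}^n\pi_kb^{-k}.
    \end{equation*}
    Then $X$ is the image of $0$ under $n$ independent random maps from the system on $\R$ with ratio $1/b$ and digits $j+t_0$ and $j+a\cdot t$.
    By rational independence and uniqueness of base $b$ expansions of integers, this system has no exact overlaps.
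    The entropy of one map is $H(\rho)+\sigma<1$, where $H(\rho)\leq\log2$ is the entropy of $\pi_1$.
    Rapaport's theorem gives $H(\lfloor b^nX\rfloor)=n(H(\rho)+\sigma)+o(n)$.
    As $\pi=(\pi_k)$ has entropy $nH(\rho)$, we obtain
    \begin{equation*}
        H\bigl(\lfloor b^nz_1(w)\rfloor\bigm|\pi\bigr)\geq n\sigma-o(n).
    \end{equation*}
    The row of $w$ determines $\pi$, and is independent of $z_1(w)$ given $\pi$.
    Its entropy is $n(h-\sigma)$.
    Hence the grid square of side $b^{-n}$ containing $z(w)$ has entropy at least $nh-o(n)$.

    By the law of large numbers, with probability $1-o(1)$ the row of $w$ is shared by at most $b^{(\sigma+\eta)n}$ words.
    The words with this property must therefore occupy at least $b^{nh-o(n)}$ squares.
    Keep one word in each square, and then keep the most populated residue class of squares modulo $11$.
    For large $n$ this is a separated $\eta$-block.

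    A separated $\eta$-block generates a strongly separated subsystem, so $\dimH K\geq h-\eta$.
    The bound $\dimH K\leq h$ always holds.
\end{proof}

\subsection{Upper bounds}
For integers $n,s\geq0$, put
\begin{equation*}
    Y_i(n,s)=\bigl\{y\in\{0,\ldots,n-1\}:S_i\cap(y,y+s]\neq\varnothing\bigr\}.
\end{equation*}
These are the indices $y$ for which $a_{i,y}$ can be detected in $T_n$ at resolution $b^{-s}$.
\begin{lemma}\label{l:upper}
    Almost surely, for all integers $n,s\geq0$,
    \begin{equation*}
        e_K(n,s)\leq\min\Bigl\{(2-h)s,\ \varepsilon\sum_{i=1}^m\#Y_i(n,s)\Bigr\}+O(\log(n+2)).
    \end{equation*}
    In particular, $e_K(n,s)\leq\min\{(2-h)s,Wn\}+O(\log(n+2))$.
\end{lemma}
\begin{proof}
    The first bound holds because $K\subset\R^2$.
    If $0\leq y<n$ and $y\notin Y_i(n,s)$, then $b^yt_i\in\Z+[0,b^{-s}]$.
    So fixing $a_{i,y}$ for all $i$ and all $y\in Y_i(n,s)$ confines $t\cdot A$ modulo $1$ to an arc of length $mnb^{1-s}$.
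    Therefore
    \begin{equation*}
        \log N_{b^{-s}}(T_n)\leq\varepsilon\sum_{i=1}^m\#Y_i(n,s)+O(\log(n+2)).
    \end{equation*}
    Since $N_{b^{-s}}(K)=O(b^{hs})$, Lemma~\ref{l:sumset} completes the proof.
\end{proof}

\section{Lower bounds for the branching function}
We show that Lemma~\ref{l:upper} is sharp in two situations: when the support of $t$ consists of short runs, and, for most ratios $s/n$, inside a long run.

\subsection{Short runs of digits}
Assume the hypotheses of Theorem~\ref{it:formula}, and put $R=\varepsilon^{-1}\load\cQ$ and $\Lambda=2R+5$.
Fix a rational $\eta>0$ with
\begin{equation}\label{e:room}
    \load\cQ+\sigma+\eta\leq1,
\end{equation}
and an $\eta$-block $Z_0\subset\cI^{L_0}$.
Implicit constants may depend on these choices.

A run near position $u$ has only about $u^{2/3}$ random digits, so we work over about $\sqrt u$ scales at a time.
For a large integer $u$, let
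\begin{equation*}
    L=L_0\lceil\sqrt u\rceil,\qquad Z=Z_0^{L/L_0}\subset\cI^L,\qquad X=b^{-L}\cD_L\subset[0,1),
\end{equation*}
and
\begin{equation*}
    \cP_u=\{(i,Q):Q\in\cQ_i\cap[\eta u,u]\text{ and }Q\notin S_i\}.
\end{equation*}
Then $\#\cP_u\leq R$ for large $u$.
For $(i,Q)\in\cP_u$ put
\begin{equation*}
    \omega_{i,Q}=\sum_{k\in S_i,\ k>Q}\tau_{i,k}b^{Q-k}\in[0,1],
\end{equation*}
and for $P\subset\cP_u$ define $F_P\colon Z\times X^P\to[0,R+2]\times[0,1]$ by
\begin{equation*}
    F_P(w,\xi)=z(w)+\Bigl(\sum_{(i,Q)\in P}\omega_{i,Q}\,\xi_{i,Q},\ 0\Bigr).
\end{equation*}
\begin{lemma}\label{l:step}
    Almost surely, if $Z_0$ is separated, then for all large $u$ and all $P\subset\cP_u$ the image of $F_P$ contains a $\Lambda b^{-L}$-separated set of size at least $u^{-3}\#(Z\times X^P)$.
\end{lemma}
\begin{proof}
    Let $t'$ be obtained from $t$ by keeping only the digits in positions at most $\eta u$.
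    Let $\omega_{i,Q}'$ consist of the first $L$ digits of $\omega_{i,Q}$.
    For large $u$ we have $L\leq(\eta u)^{2/3}$.
    Hence the positions $(Q,Q+L]$ with $(i,Q)\in\cP_u$ lie in $S_i$, and for fixed $i$ these ranges are disjoint because $Q\notin S_i$.
    So the $\omega_{i,Q}'$ are uniform on $b^{-L}\{0,\ldots,b^L-1\}$, independent of each other and of $t'$.

    Define $F_P'$ like $F_P$, using $t'$ and $\omega'$.
    Then $|F_P-F_P'|\leq(R+1)b^{-L}$ for large $u$.
    Say that two elements of $Z\times X^P$, possibly equal, \emph{collide} if their images under $F_P'$ are within $(\Lambda+2R+2)b^{-L}$.

    Condition on $t'$, and suppose that the points $z(w)$, $w\in Z_0$, computed with $t'$, are $9b^{-L_0}$-separated.
    If $Z_0$ is separated, this holds for all large $u$.
    Two words of $Z$ which first differ in their $k$th factor from $Z_0$ then give points at distance at least $7b^{-kL_0}$.

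    Fix $(w,\xi)$, and consider the elements $(w',\xi')$ that collide with it.
    There are $O(1)$ of these with $\xi'=\xi$.
    Otherwise $b^{-l-1}<|\xi-\xi'|\leq b^{-l}$ for some integer $0\leq l\leq L$, and we make three observations.
    \begin{itemize}
        \item There are $O(b^{\varepsilon R(L-l)})$ choices of $\xi'$.
        \item A collision forces $w'$ to have one of $O(1)$ rows, and $z(w')$ to be within $O(b^{-l})$ of $z(w)$.
            The second condition determines the first $l-O(1)$ letters of $w'$.
            Since $Z_0$ is an $\eta$-block, there are $O(b^{(\sigma+\eta)(L-l)})$ choices of $w'$.
        \item Given $(w',\xi')$, take a coordinate $(i,Q)$ in which $\xi$ and $\xi'$ differ by more than $b^{-l-1}$.
            Conditionally on the other variables, a collision confines $\omega_{i,Q}'$ to an interval of length $O(b^{l-L})$.
            This has probability $O(b^{l-L})$.
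    \end{itemize}
    By \eqref{e:room}, the product of these three bounds is $O(1)$.
    So the expected number of ordered colliding pairs is $O(L)\cdot\#(Z\times X^P)$.

    There are at most $2^R$ choices of $P$.
    By Markov's inequality and the Borel--Cantelli lemma, almost surely on the event that $Z_0$ is separated, there are at most $u^3\#(Z\times X^P)$ ordered colliding pairs for all large $u$ and all $P$.
    By Tur\'an's theorem, there is then a set of at least $u^{-3}\#(Z\times X^P)$ elements of which no two collide.
    Their images under $F_P$ are $\Lambda b^{-L}$-separated.
\end{proof}

\subsection{Proof of the branching formula}
\begin{proof}[Proof of Theorem~\ref{it:formula}]
    The dimension is given by Lemma~\ref{l:blocks}.
    Since the load is finite, $\#(\cQ_i\cap[1,u])=O(\log u)$.
    We may therefore assume that $n=v$ and $s=u-v$ are integers.
    Moreover,
    \begin{equation*}
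        \#Y_i(n,s)=\bigl|[0,n]\cap(\cQ_i-[0,s])\bigr|+O(u^{2/3}\log u).
    \end{equation*}
    The upper bound now follows from Lemma~\ref{l:upper}.

    For the lower bound, we may assume that Lemma~\ref{l:step} applies to all of the countably many choices of $\eta$ and $Z_0$.
    Fix $\eta$ and a separated $\eta$-block $Z_0$, and let $u$ be large.

    Discard from $Y_i(n,s)$ those $y$ with $y<\eta u$ or $y+1\in S_i$.
    This removes at most $\eta u+o(u)$ elements.
    For each remaining $y$, let $Q+1$ be the least element of $S_i$ greater than $y$.
    Then $y<Q<y+s$ and $(i,Q)\in\cP_u$, and since $S_i\cap(y,Q]=\varnothing$,
    \begin{equation}\label{e:reveal}
        b^yt_i\equiv b^{y-Q}\omega_{i,Q}\pmod1.
    \end{equation}
    The remaining $y$ which give a particular pair $(i,Q)$ form an interval of integers $J_{i,Q}\subset(Q-s,Q)$.
    For $0\leq l<\lfloor s/L\rfloor$, let $P_l$ be the set of pairs $(i,Q)$ such that $J_{i,Q}$ contains all of the integers in $[Q-(l+1)L,Q-lL)$.
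    These ranges cover all but at most $2L$ elements of each $J_{i,Q}$, so
    \begin{equation}\label{e:active}
        L\sum_l\#P_l\geq\sum_{i=1}^m\#Y_i(n,s)-m\eta u-o(u).
    \end{equation}

    Choose any $(w_l,\xi_l)\in Z\times X^{P_l}$ for each $l$.
    Define $A\in\cD_n^m$ by requiring
    \begin{equation*}
        \sum_{y=Q-(l+1)L}^{Q-lL-1}a_{i,y}b^{y-Q}=b^{-lL}(\xi_l)_{i,Q}\qquad\text{for all $l$ and all }(i,Q)\in P_l,
    \end{equation*}
    and setting the other $a_{i,y}$ equal to zero.
    This is possible because, for each $i$, the ranges of $y$ are disjoint.
    By \eqref{e:reveal},
    \begin{equation}\label{e:points}
        \sum_lb^{-lL}F_{P_l}(w_l,\xi_l)\in z(w_0w_1\cdots)+(t\cdot A,0)+\Z^2\subset K+T_n+\Z^2.
    \end{equation}
    The points \eqref{e:points} lie in a fixed bounded set, and hence in $O(1)$ translates of $K+T_n$.

    Now let each $F_{P_l}(w_l,\xi_l)$ range over the set provided by Lemma~\ref{l:step}.
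    If two sequences first differ at index $l$, the corresponding points \eqref{e:points} are at distance at least
    \begin{equation*}
        b^{-(l+1)L}\bigl(\Lambda-2(R+2)\bigr)\geq b^{-s}.
    \end{equation*}
    By Lemma~\ref{l:sumset},
    \begin{equation*}
        \beta_K(n+s,n)\geq\sum_l\bigl((h-\eta)L+\varepsilon L\,\#P_l-3\log u\bigr)-O(1).
    \end{equation*}
    There are $O(\sqrt u)$ terms, so \eqref{e:active} gives
    \begin{equation*}
        e_K(n,s)\geq\varepsilon\sum_{i=1}^m\#Y_i(n,s)-(1+W)\eta u-o(u).
    \end{equation*}
    Letting $\eta\to0$ completes the proof.
\end{proof}

\subsection{Long runs of digits}
We return to a general support $(S_i)$, and write $\sigma'=(1-2/b)\log c$.
\begin{proposition}\label{p:long}
    Almost surely, the following holds.
    Consider any sequence of triples of positive integers $(k,n,s)$ such that $u=n+s\to\infty$, $k=o(u)$, and each $S_i$ contains all of the integers in $(k,u]$.
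    Then along this sequence
    \begin{align}
        e_K(n,s)&\geq\min\{Wn,\ (1-\sigma)s\}-o(u),\label{e:long-1}\\
        e_K(n,s)&\geq(2-h)s+\min\{0,\ Wn-(1-\sigma')s\}-o(u).\label{e:long-2}
    \end{align}
\end{proposition}
\begin{proof}
    Fix a triple with $k<u$ for which each $S_i$ contains the integers in $(k,u]$.
    Let $Z$ be a deterministic set of words of a common length at most $s$, at most $\Gamma$ of which have any given row.
    Let $\cA$ consist of those $A\in\cD_n^m$ whose coordinates are all divisible by $b^{k+1}$, so that $\#\cA\geq b^{W(n-k-1)}$.
    We count the grid squares of side $b^{-s}$ in $(\R/\Z)\times\R$ which are occupied by the points
    \begin{equation*}
        z(w)+(t\cdot A,0),\qquad(w,A)\in Z\times\cA.
    \end{equation*}

    The points given by $(w,A)$ and $(w',A')$ can only share a square if $w$ and $w'$ have the same row.
    Suppose that $A_i\neq A_i'$ for some $i$.
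    The difference of the first coordinates is an affine function of $t$, in which the coefficient $\alpha$ of $t_i$ satisfies $|\alpha-(A_i-A_i')|<1$.
    Thus $b^k\leq|\alpha|\leq b^n$.
    Condition on all digits of $t$ other than $\tau_{i,k+1},\ldots,\tau_{i,u}$.
    The difference is then uniformly distributed on an arithmetic progression with $b^{u-k}$ terms and step $|\alpha|b^{-u}\leq b^{-s}$.
    The number of terms times the step is at least $1$.
    So the difference is within $b^{-s}$ of an integer with probability $O(b^{-s})$.

    Let $V$ be the number of ordered pairs with $A\neq A'$ which share a square.
    By Markov's inequality,
    \begin{equation}\label{e:V}
        V\leq u^4\,\#Z\cdot\Gamma\cdot(\#\cA)^2\,b^{-s}
    \end{equation}
    outside an event of probability $O(u^{-4})$.
    If the points $z(w)$, $w\in Z$, are $b^{-s}$-separated, then only $O(\#Z\cdot\#\cA)$ ordered pairs with $A=A'$ share a square.
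    In that case \eqref{e:V}, the Cauchy--Schwarz inequality and Lemma~\ref{l:sumset} give
    \begin{equation}\label{e:CS}
        \beta_K(n+s,n)\geq\log\#Z+\min\{Wn,\ s-\log\Gamma\}-O(k+\log u).
    \end{equation}
    There are at most $u^2$ triples for each $u$.
    So if $Z$ is a deterministic function of $s$, then almost surely \eqref{e:V} holds for all triples with $u$ large.
    We apply this to countably many such functions.

    First, take $Z=Z_0^{\lfloor s/L_0\rfloor}$ and $\Gamma=b^{(\sigma+\eta)s}$, where $\eta$ is rational and $Z_0\subset\cI^{L_0}$ is an $\eta$-block.
    When $Z_0$ is separated, \eqref{e:CS} applies.
    Using Lemma~\ref{l:blocks} and letting $\eta\to0$, we obtain \eqref{e:long-1}.

    Second, by Markov's inequality, at least half of the $b^s$ rows of length $s$ have at least $(1-2/b)s$ non-zero entries.
    In each such row choose exactly $\Gamma=c^{\lceil(1-2/b)s\rceil}$ words which use no special digit other than $(0,0)$.
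    The resulting points $z(w)$ are distinct elements of $b^{-s}\Z^2$.
    Here $\log\Gamma=\sigma's+O(1)$ and $\log\#Z=(1+\sigma')s+O(1)$, so \eqref{e:CS} gives \eqref{e:long-2}.
\end{proof}

\section{Attainable spectra}
We now choose the supports so as to realize a given function.
All of our data will be obtained as follows.
Given $0<\gamma<1$, $m\in\N$ and $0<\varepsilon^*<\gamma/m$, take $c=\lceil b^\gamma\rceil$ and $p=\lceil b^{\varepsilon^*}\rceil$.
As $b\to\infty$ we have $\rho\to0$, and so
\begin{equation}\label{e:limits}
    \varepsilon\to\varepsilon^*,\qquad\sigma\to\gamma,\qquad\sigma'\to\gamma,\qquad h\to1+\gamma.
\end{equation}
In particular, this datum is regular for large $b$.
We say that it has \emph{type} $(\gamma,m,\varepsilon^*)$.

\subsection{A corner at an arbitrary position}
By Theorem~\ref{it:formula}, each element of a schedule contributes at every level, and $E_K$ takes a supremum over the levels.
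We control this supremum by using the coordinates of $t$ in pairs.
One coordinate determines which level is extremal, and the other produces a corner at a chosen position.

For $q>0$, write
\begin{equation*}
    G(q)=\{1,\ldots,\lfloor q\rfloor\}\cup\{q\}\qquad\text{and}\qquad\lambda_q(n,s)=\bigl|[0,n]\cap(G(q)-[0,s])\bigr|.
\end{equation*}
\begin{lemma}\label{l:pin}
    Let $r\in\N$, $0<q\leq r$ and $x\geq1/r$.
    Then for all real $n>0$,
    \begin{equation*}
        \lambda_r(n,xn)+\lambda_q(n,xn)\leq n\bigl(1+\min\{1,qx\}\bigr),
    \end{equation*}
    with equality when $n=1/x$.
\end{lemma}
\begin{proof}
    Put $s=xn$ and $y=qx$.
    Clearly $\lambda_q(n,s)\leq\min\{n,q\}=n\min\{1,y/s\}$.
    Also $\lambda_r(n,s)\leq n\min\{1,s\}$, since for $s<1$ the set $G(r)-[0,s]$ covers at most the final proportion $s$ of each interval $(k-1,k)$.
    This proves the inequality for $s\geq1$.
    For $s<1$ it remains to note that
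    \begin{equation*}
        \min\{1,y/s\}-\min\{1,y\}\leq1-s,
    \end{equation*}
    because the left side is largest when $y=s$.

    If $n=1/x$, then $s=1$ and $n\leq r$, so $\lambda_r(n,s)=n$ and $\lambda_q(n,s)=\min\{n,q\}$.
\end{proof}
Several pairs together allow the height of the corner to vary continuously.
\begin{lemma}\label{l:corner}
    Let $r,M\in\N$, $x_0\geq1/r$ and $0\leq y\leq M$.
    There are $q_1,\ldots,q_M\in[0,r]$ such that $g(x)=\sum_{i=1}^M\min\{1,q_ix\}$ satisfies
    \begin{equation*}
        g(x)=\frac{yx}{x_0}\quad\text{for }x\leq x_0,\qquad\text{and}\qquad g'(x)\leq\frac1x\quad\text{for almost every }x>x_0.
    \end{equation*}
\end{lemma}
\begin{proof}
    Take $\lfloor y\rfloor$ of the $q_i$ equal to $1/x_0$.
    If $y$ is not an integer, take one more equal to $(y-\lfloor y\rfloor)/x_0$.
    Take the rest equal to zero.
\end{proof}

\subsection{Suprema of profiles}
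Fix $r,M,\nu\in\N$.
Fix also a regular datum $D_0$ and a finite, possibly empty, list of regular data $(D_\ell)_{\ell\in\cL}$, all with the same base $b$.
Repetitions are allowed.
We use subscripts for the associated quantities, and write $\kappa_\ell=2-h_\ell$.
Assume that
\begin{equation}\label{e:D0}
    m_0=2M\qquad\text{and}\qquad rW_0<1-\sigma_0.
\end{equation}
\begin{definition}
    A \emph{profile} is a function of the form
    \begin{equation*}
        \Pi(x)=\nu\varepsilon_0\sum_{i=1}^M\bigl(1+\min\{1,q_ix\}\bigr)+\sum_{\ell\in B}\min\{\kappa_\ell x,W_\ell\},
    \end{equation*}
    where $q_1,\ldots,q_M\in[0,r]$ and $B\subset\cL$.
    It is \emph{sharp} at $x$ if each $\ell\in B$ satisfies either $W_\ell\leq(1-\sigma_\ell)x$ or $W_\ell\geq(1-\sigma_\ell')x$.
\end{definition}
\begin{proposition}\label{p:sup}
    Let $J\subset[1/r,\infty)$ be a compact interval and let $E\colon J\to\R$ be continuous.
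    Suppose that for each $x_0\in J$ there is a profile $\Pi$, sharp at $x_0$, with $\Pi\leq E$ on $J$ and $\Pi(x_0)=E(x_0)$.
    Then there is a self-similar set $K\subset\R^d$ with $d\leq2(\nu+\#\cL)$ such that $E_K=E$ on $J$.
\end{proposition}
\begin{proof}
    Choose one such profile for each point of a countable dense subset of $J$.
    Let $(x_j)_{j>r}$ list these points, each infinitely often.
    Let $\Pi_j$ be the profile chosen for $x_j$, with parameters $q_{i,j}$ and $B_j$.
    We delete from $\cL$ the indices which lie in no $B_j$.

    The $j$th \emph{stage} of the construction uses positions in
    \begin{equation*}
        U_j=[N_j/j,\ jN_j],\qquad\text{where }N_j=(j!)^3.
    \end{equation*}
    Note that $\max U_j=o(\min U_{j+1})$.
    For the datum $D_0$, define a schedule by setting, for $1\leq i\leq M$,
    \begin{equation*}
        \cQ_i=\bigcup_{j>r}N_jG(r)\qquad\text{and}\qquad\cQ_{M+i}=\bigcup_{j>r}\bigl\lceil N_jG(\max\{q_{i,j},1/j\})\bigr\rceil,
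    \end{equation*}
    where the ceiling is applied to each element.
    Each stage adds at most $r$ points of $U_j$ to each of these sets, so $\load\cQ\leq rW_0<1-\sigma_0$.
    Let $K_0$ be a set given by Theorem~\ref{it:formula}.
    For $\ell\in\cL$, take every support $S_i$ to be $\N\cap\bigcup_{j:\ell\in B_j}U_j$.
    Let $K_\ell$ be a corresponding set satisfying Lemmas~\ref{l:blocks} and~\ref{l:upper} and Proposition~\ref{p:long}.
    We show that the self-similar set
    \begin{equation*}
        K=K_0^\nu\times\prod_{\ell\in\cL}K_\ell
    \end{equation*}
    has the required property.

    Fix $x\in J$ and let $n\to\infty$.
    Let $j=j(n)$ be maximal with $\min U_j\leq(1+x)n$.
    At level $n$ and depth $xn$, later stages contribute nothing to Theorem~\ref{it:formula} or to the sets $Y_i$ in Lemma~\ref{l:upper}.
    Earlier stages contribute $O(\max U_{j-1})=o(n)$.
    Thus Theorem~\ref{it:formula} and Lemma~\ref{l:pin}, rescaled by $N_j$, give
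    \begin{equation}\label{e:K0}
        e_{K_0}(n,xn)\leq n\varepsilon_0\sum_{i=1}^M\bigl(1+\min\{1,q_{i,j}x\}\bigr)+o(n).
    \end{equation}
    By Lemma~\ref{l:upper},
    \begin{equation}\label{e:Kl}
        e_{K_\ell}(n,xn)\leq\begin{cases}
            n\min\{\kappa_\ell x,W_\ell\}+o(n)&:\ell\in B_j,\\
            o(n)&:\ell\notin B_j.
        \end{cases}
    \end{equation}
    By \eqref{e:product}, it follows that $e_K(n,xn)\leq n\Pi_j(x)+o(n)$.
    Hence $E_K(x)\leq E(x)$.

    Now let $x$ be a point of the dense set, let $j\to\infty$ through the indices with $x_j=x$, and take $n=N_j/x$.
    Then \eqref{e:K0} is an equality, by the equality case of Lemma~\ref{l:pin}.
    For $\ell\in B_j$, Proposition~\ref{p:long} applies to the triples $(N_j/j,\lfloor n\rfloor,N_j)$.
    Since $\Pi_j$ is sharp at $x$, either \eqref{e:long-1} or \eqref{e:long-2} shows that \eqref{e:Kl} is an equality.
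    For $\ell\notin B_j$ it is an equality by Lemma~\ref{l:sumset}, since $K_\ell$ has box dimension $h_\ell$.
    So $E_K(x)\geq\Pi_j(x)=E(x)$.
    As $E_K$ and $E$ are continuous, they agree on $J$.
\end{proof}

\subsection{The planar case}
For the rest of the paper, $J=[x_1,x_2]$ is the image of $I$ under $\theta\mapsto1/\theta-1$, and $r=\lceil1/x_1\rceil$.
\begin{proof}[Proof of Theorem~\ref{it:plane}]
    Take $M=\lceil4x_2/x_1\rceil$, $\nu=1$ and $\cL=\varnothing$.
    Let $D_0$ have type $(1/2,2M,\varepsilon^*)$ with $2Mr\varepsilon^*<1/2$, and take $b$ so large that $D_0$ is regular and \eqref{e:D0} holds.
    Put $c_3=2\varepsilon_0/x_1$, and define
    \begin{equation*}
        F(x)=c_3x\Bigl(1+\chi\Bigl(\frac1{1+x}\Bigr)\Bigr)\qquad\text{and}\qquad E=M\varepsilon_0+F.
    \end{equation*}
    On $J$ the quotient $F(x)/x$ is decreasing, and $0\leq F\leq M\varepsilon_0$.
    Moreover, almost everywhere,
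    \begin{equation*}
        F'(x)\geq c_3\Bigl(1-\frac{x}{(1+x)^2}\Bigr)\geq\frac{3c_3}4\geq\frac{\varepsilon_0}x.
    \end{equation*}
    Given $x_0\in J$, apply Lemma~\ref{l:corner} with $y=F(x_0)/\varepsilon_0$.
    The profile $\varepsilon_0(M+g)$ equals $E$ at $x_0$.
    It is at most $E$ to the left of $x_0$ since $F(x)/x$ is decreasing, and to the right of $x_0$ by the bound on $F'$.

    Proposition~\ref{p:sup} gives a planar self-similar set $K$ of dimension $h_0$ with $E_K=E$ on $J$.
    By \eqref{e:change}, for $\theta\in I$,
    \begin{equation*}
        \dimAs\theta K=(h_0+c_3-M\varepsilon_0)+\frac{M\varepsilon_0}{1-\theta}+c_3\chi(\theta).
    \end{equation*}
    The three constants depend only on $I$, and they are positive since $M\varepsilon_0<1<h_0$.
\end{proof}

\subsection{Proof of the classification}
To treat a general function, we use the factors with long runs to approximate its value and slope near a point $x_0$.
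The factor with short runs then corrects the value exactly.
It also supplies a corner which absorbs the error in the slope.
\begin{proof}[Proof of Theorem~\ref{it:class}]
    The first half is Lemma~\ref{l:necessary}.
    For the second half, let $E_*(x)=x\psi(1/(1+x))$.
    Since the inequalities \eqref{e:cone-E} are strict, there is a $\delta>0$ such that
    \begin{equation*}
        5\delta\leq xE_*'(x)\leq E_*(x)-5\delta\qquad\text{for all }x\in J.
    \end{equation*}
    Put $\zeta=\delta/(100x_2)$.
    Choose $0<\eta<x_1/4$ such that $|E_*'(x)-E_*'(x_0)|\leq\zeta/2$ whenever $x,x_0\in J$ and $|x-x_0|\leq3\eta$.
    Every $E$ sufficiently close to $E_*$ in the Lipschitz norm satisfies $|E-E_*|\leq\delta$ and, for almost every $x\in J$,
    \begin{gather}
        4\delta\leq xE'(x)\leq E(x)-4\delta,\label{e:slack}\\
        |E'(x)-E_*'(x_0)|\leq\zeta\qquad\text{whenever }x_0\in J\text{ and }|x-x_0|\leq3\eta.\label{e:flat}
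    \end{gather}
    By \eqref{e:change}, it suffices to verify the hypothesis of Proposition~\ref{p:sup} for each such $E$.

    \medskip\noindent\emph{Choice of the data.}
    Take $M=200$, and choose $\nu$ so large that $\varepsilon^*=\delta/(100\nu)$ satisfies $2Mr\varepsilon^*<1/2$.
    Let $D_0$ have type $(1/2,2M,\varepsilon^*)$.
    Next, choose $0<\kappa^*<\min\{1,\zeta\}$ with
    \begin{equation*}
        \kappa^*(x_2+2\eta)<\min\{1-\kappa^*,\ \delta/100\}.
    \end{equation*}
    For each $y\in\eta\Z\cap[x_1-2\eta,x_2+2\eta]$, take a datum of type $(1-\kappa^*,1,\kappa^*y)$.

    By \eqref{e:limits}, we can fix a common base $b$ so large that all of these data are regular, \eqref{e:D0} holds, and $\bar\varepsilon\coloneqq\nu\varepsilon_0$ lies in $[0.009\delta,0.011\delta]$.
    We can also ensure that the datum attached to $y$ has $0<\kappa\leq\zeta$ and $0<W\leq\delta/100$, and that
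    \begin{equation}\label{e:corners}
        \frac W\kappa,\quad\frac W{1-\sigma},\quad\frac W{1-\sigma'}\quad\text{all lie in }(y-\eta,y+\eta).
    \end{equation}
    The list $\cL$ consists of many copies of each of these finitely many data.
    The integers $k_\pm$ below are bounded uniformly in $x_0$, so finitely many copies suffice.

    \medskip\noindent\emph{Choice of the profile.}
    Fix $x_0\in J$.
    Choose grid points $y_-\in[x_0-2\eta,x_0-\eta]$ and $y_+\in[x_0+\eta,x_0+2\eta]$.
    Write $\kappa_\pm$ and $W_\pm$ for the quantities attached to their data, and $x_\pm=W_\pm/\kappa_\pm$.
    By \eqref{e:corners},
    \begin{equation*}
        x_0-3\eta<x_-<x_0<x_+<x_0+3\eta.
    \end{equation*}
    Choose an integer $k_+\geq0$ with
    \begin{equation}\label{e:slope}
        \Bigl|k_+\kappa_+-E_*'(x_0)+\frac\delta{2x_0}\Bigr|\leq\zeta.
    \end{equation}
    Then $E(x_0)-k_+\kappa_+x_0-M\bar\varepsilon\geq(4+0.5-0.01-2.2)\delta>\delta$.
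    So there is an integer $k_-\geq0$ such that
    \begin{equation*}
        F\coloneqq E(x_0)-k_+\kappa_+x_0-M\bar\varepsilon-k_-W_-\in[\delta,1.01\delta].
    \end{equation*}
    Let $g$ be given by Lemma~\ref{l:corner} with $y=F/\bar\varepsilon\leq M$, and consider the profile
    \begin{equation*}
        \Pi(x)=\bar\varepsilon\bigl(M+g(x)\bigr)+k_-\min\{\kappa_-x,W_-\}+k_+\min\{\kappa_+x,W_+\}.
    \end{equation*}
    It is sharp at $x_0$ by \eqref{e:corners}, and $\Pi(x_0)=E(x_0)$ by the definition of $F$.

    \medskip\noindent\emph{Comparison with $E$.}
    In what follows, $x$ ranges over $J$ and inequalities between derivatives hold almost everywhere.
    Recall that $\zeta\leq\delta/(100x_0)$.
    For $x_0<x<x_+$, by \eqref{e:slope} and \eqref{e:flat},
    \begin{equation*}
        \Pi'(x)\leq k_+\kappa_++\frac{\bar\varepsilon}{x_0}\leq E_*'(x_0)-\zeta\leq E'(x).
    \end{equation*}
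    For $x>x_+$, we have $\Pi'(x)\leq\bar\varepsilon/x\leq E'(x)$ by \eqref{e:slack}.
    So $\Pi\leq E$ to the right of $x_0$.

    For $x_-<x<x_0$, similarly,
    \begin{equation*}
        \Pi'(x)=k_+\kappa_++\frac F{x_0}\geq E_*'(x_0)+\zeta\geq E'(x),
    \end{equation*}
    so $\Pi\leq E$ on $[x_-,x_0]\cap J$.
    Finally, for $x\leq x_-$ the quotient $(\Pi(x)-M\bar\varepsilon)/x$ is constant.
    On the other hand, $(E(x)-M\bar\varepsilon)/x$ is decreasing by \eqref{e:slack}, since $M\bar\varepsilon\leq4\delta$.
    The inequality $\Pi\leq E$ therefore extends from $x_-$ to all smaller $x\in J$.

    Thus $\Pi\leq E$ on $J$, and Proposition~\ref{p:sup} completes the proof.
\end{proof}

\end{document}
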